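\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\hL}{\hat\Lambda}
\newcommand{\hf}{\hat f}
\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\newcommand{\bR}{\mathbf R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Markov partitions and SRB measures in Banach spaces]{Markov Partitions and SRB Measures for Nonuniformly Hyperbolic Attractors in Banach Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Markov partition, SRB measure, measure of maximal entropy, nonuniform hyperbolicity, infinite dimensional dynamical systems}

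\begin{abstract}
We construct symbolic dynamics for dissipative maps of a Banach space. We assume no uniform hyperbolicity, no dominated splitting, and no injectivity of the map or of its derivative. We show that (i) for each small $\chi>0$, one finite-to-one H\"older coding by a countable Markov shift captures all ergodic measures whose Lyapunov exponents avoid $[-\chi,\chi]$; (ii) ergodic hyperbolic measures that satisfy Pesin's formula, or are equilibrium states of H\"older functions, are Bernoulli up to a period; (iii) a smooth map that has positive entropy and does not expand areas has a finite, nonzero number of ergodic measures of maximal entropy, and they mix exponentially up to a period.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the ergodic theory of infinite dimensional dynamical systems, such as the period maps of periodically forced dissipative partial differential equations. Eckmann and Ruelle \cite{ER} proposed to describe the chaotic motion of such systems through Lyapunov exponents, entropy and distinguished invariant measures; see also Young \cite{Y}. The local theory was provided by Ruelle \cite{R}, Ma\~n\'e \cite{M} and Thieullen \cite{T}. We address the global questions. How many distinguished measures are there, how random are they, and how many periodic orbits accompany them?

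For Axiom A diffeomorphisms these questions were answered by the Markov partitions of Sinai \cite{Si} and Bowen \cite{Bo}. Without uniform hyperbolicity, Katok \cite{K} showed that hyperbolic measures are approximated by horseshoes. A horseshoe usually carries neither the measure nor all of its entropy, and this loss was removed by Sarig \cite{Sa1}. He coded all sufficiently hyperbolic measures of a surface diffeomorphism by one countable Markov shift, in a finite-to-one way. Ben Ovadia \cite{BO} extended the coding to diffeomorphisms of any finite dimension. Araujo, Lima and Poletti \cite{ALP} treated noninvertible maps with singularities, for measures that do not approach the singular set too fast.

Buzzi, Crovisier and Sarig then proved that a $C^\infty$ surface diffeomorphism with positive entropy has finitely many ergodic measures of maximal entropy \cite{BCS1}, and that these mix exponentially up to a period \cite{BCS2,BCS3}. For the existence of SRB measures of smooth diffeomorphisms we refer to Ben Ovadia and Burguet \cite{BOB}.

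In infinite dimensions, Lian and Young \cite{LY} proved the analogue of Katok's theorem. Li and Shu \cite{LSh} and Blumenthal and Young \cite{BY} related SRB measures to Pesin's entropy formula. Lu, Wang and Young \cite{LWY} found SRB measures for periodically forced parabolic equations. Lian, Liu and Lu \cite{LLL,LLL2} constructed SRB measures for partially hyperbolic attractors. In \cite{LLL} they also built Markov partitions for \emph{uniformly} hyperbolic attractors in a Hilbert space, and deduced finiteness, uniqueness and mixing results when the splitting is H\"older continuous. We know of no finite-to-one coding of hyperbolic measures in infinite dimensions beyond the uniform case.

Two features of the finite dimensional constructions are missing here. They use a lower bound on the derivative, at least away from a small singular set. For a parabolic equation the derivative is compact, so every point is singular. They also discretize Pesin charts by using the compactness of bounded sets of matrices, which has no counterpart for operators.

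Our results are summarized below. They are stated precisely in the next section.

\medskip
\noindent{\bf Theorem.} {\it Let $f$ be a $C^{1+\alpha}$ map of a separable Banach space, and let $\Lambda$ be a compact attractor on which the derivative is quasi-compact in the sense of C2) below.
\begin{itemize}
\item[(i)] {\bf Coding:} For each small $\chi>0$, there is a H\"older coding by a countable Markov shift which is finite-to-one on recurrent sequences and captures every ergodic measure with no exponent in $[-\chi,\chi]$.
\item[(ii)] {\bf Bernoulli property:} Ergodic hyperbolic measures satisfying Pesin's formula, and ergodic hyperbolic equilibrium states of a H\"older function, are Bernoulli up to a period. There are at most countably many of them.
\item[(iii)] {\bf Finiteness and exponential mixing:} Suppose that $f$ is $C^\infty$, does not expand areas on $\Lambda$, and has topological entropy $h>0$. Then the number of ergodic measures of maximal entropy is finite and nonzero, and each mixes exponentially up to a period.
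\item[(iv)] {\bf Periodic orbits:} In the situation of {\rm(iii)}, $f^n$ has at least $\mathrm{const}\cdot e^{nh}$ fixed points for all large multiples $n$ of some integer.
\end{itemize}}
\medskip

\noindent{\bf Remark:} Parts (iii) and (iv) assume no hyperbolicity. Part (i) puts no condition on the critical set, so it goes beyond \cite{ALP} for smooth maps in finite dimensions as well.

The coding uses no charts. We measure the hyperbolicity of an orbit by the best constant $K$ in a weighted a priori estimate for the linearized equation, in the spirit of Mather \cite{Ma}. This constant changes by a bounded factor under small perturbations, with no loss in the rate $\chi$. It is determined by two seminorms, one attached to the past and one to the future. Quasi-compactness makes the families of these seminorms totally bounded, and this is what we discretize.

Several ideas are borrowed. The two-step scheme (first a locally finite cover, then its refinement), the one-sided tempered envelopes and the role of recurrence are due to Sarig \cite{Sa1}. The refinement and the bound on its multiplicity are due to Sinai and Bowen \cite{Bo,Bo2}. In (iii) we use Yomdin's reparametrizations \cite{Yo}, the neutral blocks of \cite{BCS2} (see also Burguet \cite{Bu}), and the route to exponential mixing through strong positive recurrence of \cite{BCS3}.

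The paper is organized as follows. Section \ref{S:set} contains the setting and the statements. The coding is constructed in Section \ref{S:code}. Section \ref{S:srb} treats SRB measures and equilibrium states, and Section \ref{S:mme} treats maps that do not expand areas. The known results that we use on Lyapunov exponents and on Markov shifts are stated in two appendices.

\section{Settings and Main Results}\label{S:set}

Let $X$ be a separable real Banach space, $U\subset X$ an open set and $f:U\to X$ a map. We always assume the following.
\begin{itemize}
\item[C1)] $f$ is Fr\'echet differentiable, and $Df$ is locally $\alpha$-H\"older for some $\alpha\in(0,1]$.
\item[C2)] $\Lambda\subset U$ is compact, $f(\Lambda)=\Lambda$, and
\[
\kappa:=\lim_{n\to\infty}\frac1n\log\sup_{z\in\Lambda}\|Df^n_z\|_\kappa<0 .
\]
\item[C3)] Every full orbit $(x_m)_{m\in\Z}$ contained in a certain neighborhood of $\Lambda$ is contained in $\Lambda$.
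\end{itemize}
Here $\|A\|_\kappa$ is the infimum of the $r$ such that finitely many balls of radius $r$ cover the image of the unit ball under $A$. By compactness of $\Lambda$, the inequality in C2) is equivalent to the pointwise condition of \cite{LLL}. Every attractor satisfies C3).

Fix $r_0>0$ and $D\ge4$ with the following properties. The $r_0$-neighborhood of $\Lambda$ is as in C3). On each ball $B(z,r_0)$, $z\in\Lambda$, we have $\|Df\|\le D$, and $Df$ is $\alpha$-H\"older with constant $D$.

Let $\hL$ be the compact space of full orbits $x=(x_m)_{m\in\Z}$ in $\Lambda$, with the shift $\hf$ and the metric
\[
d(x,y)=\sup_m D^{-|m|}|x_m-y_m| .
\]
We identify invariant probability measures of $f|_\Lambda$ and of $\hf$. This preserves ergodicity and entropy.

\begin{definition}
An ergodic measure $\mu$ is {\bf hyperbolic} if it has no zero Lyapunov exponent, and {\bf $\chi$-hyperbolic} if it has no exponent in $[-\chi,\chi]$. It is {\bf Bernoulli up to a period} if $(\hL,\hf,\mu)$ is isomorphic to the product of a Bernoulli scheme and a finite rotation. It satisfies {\bf Pesin's formula} if $h_\mu(f)=\sum_i\lambda_i^+(\mu)$, the exponents being counted with multiplicity.
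\end{definition}

A {\it Markov shift} $(\Sigma,\sigma)$ is the space of bi-infinite paths in a countable directed graph, with the shift map. Two paths are at distance $2^{-N}$ if $N$ is the smallest $|n|$ at which they differ. The graph is {\it locally finite} if each vertex belongs to finitely many edges. A path is {\it recurrent} if some vertex occurs at infinitely many positive times and some vertex occurs at infinitely many negative times. The set $\Sigma^\#$ of recurrent paths has full measure for every invariant probability measure.

\begin{theorem}\label{T:code}
Let $0<\chi<\min\{1,|\kappa|\}$. There are a Markov shift $\Sigma$ with a locally finite graph and a H\"older map $\pi:\Sigma\to\hL$, with $\pi\circ\sigma=\hf\circ\pi$, such that:
\begin{itemize}
\item[(a)] every point of $\hL$ has finitely many preimages in $\Sigma^\#$;
\item[(b)] for every $\chi$-hyperbolic ergodic $\mu$ there is an ergodic $m$ on $\Sigma$ such that $\pi:(\Sigma,m)\to(\hL,\mu)$ is an isomorphism;
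\item[(c)] for every ergodic $m$ on $\Sigma$, the measure $\pi_*m$ has the same entropy as $m$ and has no Lyapunov exponent in $(-\chi,\chi)$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{T:bern}
Let $\phi:\Lambda\to\R$ be H\"older. Consider the ergodic hyperbolic measures that are equilibrium states of $\phi$, and those that satisfy Pesin's formula. There are at most countably many of each kind, and all are Bernoulli up to a period.

If some ergodic hyperbolic measure has entropy $h=h_{\rm top}(f|_\Lambda)$, then there are $p\ge1$ and $c_0>0$ such that
\begin{equation}\label{E:per}
\#\{z\in\Lambda:f^nz=z\}\ge c_0e^{nh}\quad\text{for all large } n\in p\mathbb N .
\end{equation}
\end{theorem}

An {\it SRB measure} is an invariant measure with a positive exponent whose conditional measures on unstable manifolds are absolutely continuous. Theorems \ref{T:bern} and \ref{T:pesin} give the following infinite dimensional form of a theorem of Ledrappier \cite{Le}.

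\begin{cor}
Suppose that $f$ is $C^2$ and that $f$ and all $Df_z$ are injective. Then every ergodic hyperbolic SRB measure on $\Lambda$ is Bernoulli up to a period.
\end{cor}

For $v,w\in X$ let $\area(v,w)=|v|\dist(w,\R v)$. We say that $f$ {\bf does not expand areas} on $\Lambda$ if for each $\eta>0$ there is $C_\eta$ such that
\begin{equation}\label{E:area}
\area(Df^n_zv,Df^n_zw)\le C_\eta e^{\eta n}\area(v,w)
\end{equation}
for all $z\in\Lambda$, $n\ge0$ and $v,w\in X$.

\begin{theorem}\label{T:mme}
Suppose that $f$ is $C^\infty$, does not expand areas on $\Lambda$, and that $h=h_{\rm top}(f|_\Lambda)>0$. Then $f|_\Lambda$ has at least one and at most finitely many ergodic measures of maximal entropy, and \eqref{E:per} holds.

Each such measure $\mu$ is hyperbolic and Bernoulli up to a period. Moreover $\mu=\frac1p\sum_{i<p}f^i_*\mu_0$ for some $p\ge1$ and some $f^p$-invariant $\mu_0$ with the following property. For each $\eta\in(0,1]$ there are $C>0$ and $\theta<1$ such that
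\[
\Big|\int\phi\cdot(\psi\circ f^{pn})\,d\mu_0-\int\phi\,d\mu_0\int\psi\,d\mu_0\Big|\le C\theta^n\|\phi\|_{C^\eta}\|\psi\|_{C^\eta}
\]
for all $\eta$-H\"older functions $\phi,\psi$ on $\Lambda$ and all $n\ge0$.
\end{theorem}

\begin{remark}
(i) Conditions C1)--C3) hold for the period map of the two dimensional Navier--Stokes equations on a bounded domain with time-periodic force, on its global attractor. Condition \eqref{E:area} is an additional hypothesis. It says that the sum of the first two uniform Lyapunov exponents is nonpositive, and it can be tested by the trace formula \cite{Te}.

(ii) If $\Lambda$ is uniformly hyperbolic and $\chi$ is small, our graph is finite. The proof of Theorem \ref{T:bern} then gives the finiteness of ergodic SRB measures of \cite{LLL} without the H\"older hypothesis on the splitting.

(iii) The results concern discrete time. The time-one map of an autonomous equation has a zero exponent along the flow, so there they apply only through a Poincar\'e map.
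\end{remark}

\section{Proof of Theorem \ref{T:code}}\label{S:code}

Put $\beta=\min\{\alpha,\chi/\log D\}$ and $c=4/\beta$. Fix $\varepsilon>0$ with
\[
(c+1)\varepsilon\le\chi/2,\qquad \chi+\varepsilon<|\kappa| .
\]
The letter $C$ denotes constants that depend only on $f$, $\Lambda$ and the constants fixed so far.

\subsection{Hyperbolicity constants}

Let $A=(A_m)_{m\in\Z}$ be a bounded sequence of operators on $X$. For sequences $v,\xi$ in $X$ put
\[
(T_Av)_m=v_m-A_{m-1}v_{m-1},\qquad \|\xi\|_n=\sup_m e^{-\chi|m-n|}|\xi_m| .
\]
Let $K_n(A)\in(0,\infty]$ be the smallest constant such that
\begin{equation}\label{E:K}
|v_n|\le K_n(A)\,\|T_Av\|_n
\end{equation}
for all finitely supported $v$. If $K_n(A)<\infty$, then \eqref{E:K} holds whenever $|v_m|=o(e^{\chi|m|})$. To see this, cut $v$ off at $\pm N$ and let $N\to\infty$.

\begin{lemma}\label{L:pert}
Suppose that $K_m(A)<\infty$ and $K_m(A)\|B_m-A_m\|\le\frac12e^{-\chi}$ for all $m$. Then $\frac12K_n(A)\le K_n(B)\le2K_n(A)$ for all $n$.
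\end{lemma}

\begin{proof}
For finitely supported $v$ we have $|v_m|\le K_m(A)e^{\chi|m-n|}\|T_Av\|_n$. Hence $\|T_Bv-T_Av\|_n\le\frac12\|T_Av\|_n$.
\end{proof}

For $x\in\hL$ let $T_x$ and $K(x)$ stand for $T_A$ and $K_0(A)$ with $A_m=Df_{x_m}$. The function $K$ is a supremum of continuous functions, so it is Borel. Let $\ell(x)$ be the smallest element of $\{0,\varepsilon,2\varepsilon,\dots,\infty\}$ with $K(x)\le e^{\ell(x)}$. Put
\[
L^\pm(x)=\sup_{m\ge0}\big(\ell(\hf^{\pm m}x)-\varepsilon m\big),\qquad L=\max\{L^-,L^+\}.
\]
On the invariant set $\{L<\infty\}$ we have $K\le e^L$, $|L\circ\hf-L|\le\varepsilon$, and
\begin{equation}\label{E:env}
L^-\circ\hf=\max\{\ell\circ\hf,\ L^--\varepsilon\},\qquad L^+=\max\{\ell,\ L^+\circ\hf-\varepsilon\}.
\end{equation}

\begin{lemma}\label{L:ae}
Let $\mu$ be ergodic. If $\mu$ is $\chi$-hyperbolic, then $L<\infty$ almost everywhere. If $K<\infty$ almost everywhere, then $\mu$ has no exponent in $(-\chi,\chi)$.
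\end{lemma}

\begin{proof}
Use the dichotomy \eqref{E:dich} with $\chi'>\chi$ and $\varepsilon'<\min\{\varepsilon,\chi'-\chi\}$. If $v$ is finitely supported and $\xi=T_xv$, then
\[
v_n=\sum_{m\le n}A_m^{n-m}P^s_m\xi_m-\sum_{m>n}A_m^{n-m}P^u_m\xi_m .
\]
So $K(\hf^nx)\le C(x)e^{\varepsilon'|n|}$, and $L(x)<\infty$.

An Oseledets vector with exponent in $(-\chi,\chi)$ gives a solution of $T_xv=0$ with $v_0\ne0$ and $|v_m|=o(e^{\chi|m|})$. By \eqref{E:K} this forces $K(x)=\infty$.
\end{proof}

\subsection{The seminorms of the past and of the future}

For $x\in\hL$ and $w\in X$ define
\begin{align*}
p^-_x(w)&=\inf\Big\{\sup_{m\le0}e^{-\chi|m|}|(T_xv)_m|:\ v_0=w,\ v_m=0\text{ for }m\ll0\Big\},\\
p^+_x(w)&=\inf\Big\{\sup_{m\ge1}e^{-\chi m}|(T_xv)_m|:\ v_0=w,\ v_m=0\text{ for }m\gg0\Big\}.
\end{align*}
These are seminorms, with $p_x^-(w)\le|w|$ and $p_x^+(w)\le D|w|$. Directly from the definitions,
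\begin{align}
K(x)&=\sup\{|w|:\ p^-_x(w)<1,\ p^+_x(w)<1\},\label{E:Kp}\\
p^-_{\hf x}(w')&=\inf_w\ \max\{|w'-Df_{x_0}w|,\ e^{-\chi}p^-_x(w)\},\label{E:past}\\
p^+_x(w)&=e^{-\chi}\inf_{w'}\ \max\{|w'-Df_{x_0}w|,\ p^+_{\hf x}(w')\}.\label{E:fut}
\end{align}
We give seminorms the metric of uniform convergence on the unit ball.

\begin{lemma}\label{L:tb}
For each $t<\infty$ the families $\{p^+_x:L(x)\le t\}$ and $\{p^-_x:L(x)\le t\}$ are totally bounded.
\end{lemma}

\begin{proof}
Fix $\eta\in(0,\frac12)$.

{\it The future.} Take $N$ with $e^{-\chi N}<\eta$ and $\|Df^N_z\|_\kappa<1$ on $\Lambda$. Following the linearized equation up to time $N-1$, and then jumping to $0$, we see that $p^+_x(w)\le\eta|Df^N_{x_0}w|$. Cover $\Lambda$ by finitely many sets on which $Df^N$ varies by at most $1$ in norm. For each of these sets, the unit ball has a finite subset $F$ with the following property: for every $w$ in the ball there is $w'\in F$ such that $|Df^N_z(w-w')|\le4$ for all $z$ in the set. So if $x_0$ is in the set, then $p_x^+$ is determined up to $4\eta$ by its values on $F$. These values lie in $[0,D]$.

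{\it The past.} Let $R=De^{t+(\chi+\varepsilon)N}$. The operators $Df_z^N$, $z\in\Lambda$, form a compact set, and $\chi+\varepsilon<|\kappa|$. Hence for large $N$ the set $\{Df^N_zu:z\in\Lambda,\ |u|\le R\}$ has a finite $\eta$-net $F$. For $\zeta\in F$ let
\[
q_x(\zeta)=\min\Big\{3,\ \inf\big\{e^{-\chi N}p^-_{\hf^{-N}x}(u):\ |Df^N_{x_{-N}}u-\zeta|\le\eta\big\}\Big\}.
\]
Split $\{L\le t\}$ into finitely many classes such that, within a class, each $q_x(\zeta)$ varies by less than $\eta$, and each operator $Df^j_{x_{-j}}$, $0\le j<N$, varies by at most $\eta/(2Ne^{\chi N})$.

Let $x,x'$ be in the same class and let $|w|\le1$. Choose $v$ as in the definition of $p_x^-(w)$, with supremum $q\le p^-_x(w)+\eta\le2$. Put $v_m=0$ for $m>0$ and $\xi=T_xv$. Then $\|\xi\|_0\le D$, so \eqref{E:K} gives $|v_{-N}|\le R$. Choose $\zeta\in F$ within $\eta$ of $Df^N_{x_{-N}}v_{-N}$. Then $q_x(\zeta)\le q$, so there is $u'$ with
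\[
e^{-\chi N}p^-_{\hf^{-N}x'}(u')<q+\eta,\qquad |Df^N_{x'_{-N}}u'-\zeta|\le\eta .
\]
The vector $w'=Df^N_{x'_{-N}}u'+\sum_{0\le j<N}Df^j_{x'_{-j}}\xi_{-j}$ satisfies $p^-_{x'}(w')\le q+\eta$. The same formula with $x$ and $v_{-N}$ in place of $x'$ and $u'$ gives $w$. Hence $|w'-w|\le3\eta$, and $p^-_{x'}(w)\le p^-_x(w)+5\eta$.
\end{proof}

\subsection{Cells and paths}

Let $\delta>0$ be small. It will be fixed in Section \ref{SS:shadow}, and until then $C$ does not depend on it. Partition $\{L<\infty\}$ into Borel sets $V$, called {\it cells}, such that:
\begin{itemize}
\item[(V1)] $\ell$, $L^-$ and $L^+$ are constant on each cell, and for each $t$ only finitely many cells have $L\le t$;
\item[(V2)] $d(x,x')\le\delta e^{-(c+1)L(V)}$ for $x,x'\in V$;
\item[(V3)] $|p^\pm_x(w)-p^\pm_{x'}(w)|\le\frac1{64}e^{-2\ell(V)}|w|$ for $x,x'\in V$ and $w\in X$.
\end{itemize}
This is possible by Lemma \ref{L:tb}. The cells can be taken Borel for the following reason. Each function $x\mapsto p_x^\pm(w)$ is upper semicontinuous, and distances within a separable family of seminorms can be computed on a countable set of vectors $w$.

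Draw an edge $V\to V'$ if $V\cap\hf^{-1}V'\neq\emptyset$, and choose a point $x(V,V')$ in this intersection. Then delete all edges that do not lie on a cycle. Let $\Sigma_0$ be the resulting Markov shift. Every finite piece of a path in $\Sigma_0$ extends to a periodic path.

Given $\bV=(V_n)\in\Sigma_0$, we write
\[
x^n=x(V_n,V_{n+1}),\quad z_n=(x^n)_0,\quad B_n=Df_{z_n},\quad \ell_n=\ell(V_n),\quad L_n=L(V_n).
\]
The points $\hf x^{n-1}$ and $x^n$ both lie in $V_n$. In particular $|L_n-L_{n-1}|\le\varepsilon$, and $(z_n)$ is a pseudo-orbit. The next lemma is the heart of the construction. It says that errors do not accumulate along a path, in either direction.

\begin{lemma}\label{L:glue}
For every $\bV\in\Sigma_0$ we have $K_n(B)\le4e^{\ell_n}$. If $\bV$ is recurrent, then also $K_n(B)\ge\frac13K(x^n)$.
\end{lemma}

\begin{proof}
We may take $n=0$. Let $s_m=\frac1{16}e^{-\ell_m}$. By (V3), if $x,x'\in V_m$ and $|w|\le4e^{\ell_m}t$, then
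\begin{equation}\label{E:switch}
s_m|w|\le t/4,\qquad\text{and}\qquad p_x^\pm(w)\le t\ \Longrightarrow\ p^\pm_{x'}\big(w/(1+s_m)\big)\le t .
\end{equation}
The implication also holds with both inequalities strict.

{\it Upper bound.} Let $v\neq0$ be finitely supported. Let $\Theta=\max_me^{-\chi|m|-\ell_m}|v_m|$, attained at $m=j$. It suffices to show that $\Theta\le4\|T_Bv\|_0$. Suppose not, and put $t_m=\frac12\Theta e^{\chi|j|+\chi|m-j|}$. Then
\[
|(T_Bv)_m|\le t_m/2,\qquad |v_m|\le2e^{\ell_m}t_m\qquad\text{for all }m .
\]

We claim that $p^-_{x^m}(v_m)\le t_m$ for $m\le j$. This is clear for $m\ll0$. Assume it for $m-1$, where $m\le j$, and let $w=(1+s_m)v_m$. Then $|w-B_{m-1}v_{m-1}|\le t_m$ and $e^{-\chi}t_{m-1}=t_m$. So \eqref{E:past} gives $p^-_{\hf x^{m-1}}(w)\le t_m$, and \eqref{E:switch} gives the claim for $m$.

Next, $p^+_{x^m}(v_m)\le t_m$ for $m\ge j$. This is clear for $m\gg0$. Assume it for some $m>j$, and let $w=v_m/(1+s_m)$. By \eqref{E:switch}, $p^+_{\hf x^{m-1}}(w)\le t_m$ and $|w-B_{m-1}v_{m-1}|\le t_m$. So \eqref{E:fut} gives $p^+_{x^{m-1}}(v_{m-1})\le e^{-\chi}t_m=t_{m-1}$.

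Now \eqref{E:Kp} gives $|v_j|\le e^{\ell_j}t_j=|v_j|/2$, a contradiction.

{\it Lower bound.} Take any $v_0$ with $p^\pm_{x^0}(v_0)<1$, and now put $t_m=e^{\chi|m|}$. We construct $v_m$, $m\in\Z$, such that
\begin{equation}\label{E:traj}
p^\pm_{x^m}(v_m)<t_m,\qquad |(T_Bv)_m|\le2t_m .
\end{equation}
The first condition implies $|v_m|\le e^{\ell_m}t_m$.

Let $m\ge1$ and suppose $v_{m-1}$ is given. By \eqref{E:fut} there is $w$ with $|w-B_{m-1}v_{m-1}|<t_m$ and $p^+_{\hf x^{m-1}}(w)<t_m$. By \eqref{E:past} also $p^-_{\hf x^{m-1}}(w)<t_m$, so $|w|\le e^{\ell_m}t_m$. By \eqref{E:switch} we can take $v_m=w/(1+s_m)$.

Let $m\le0$ and suppose $v_m$ is given. By \eqref{E:switch}, $w=v_m/(1+s_m)$ satisfies $p^\pm_{\hf x^{m-1}}(w)<t_m$. By \eqref{E:past} there is $v_{m-1}$ with $|w-B_{m-1}v_{m-1}|<t_m$ and $p^-_{x^{m-1}}(v_{m-1})<t_{m-1}$. By \eqref{E:fut}, $p^+_{x^{m-1}}(v_{m-1})<t_{m-1}$. This completes the construction of \eqref{E:traj}.

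By recurrence there is $\ell_*$ such that $\ell_m\le\ell_*$ for infinitely many positive and infinitely many negative $m$. Given $J$, choose a finitely supported sequence $\eta_m\in[0,1]$ with $\eta_0=1$ and $|\eta_m-\eta_{m-1}|\le1/J$, such that $\eta_m\ne\eta_{m-1}$ only if $\ell_{m-1}\le\ell_*$. We have
\[
(T_B(\eta v))_m=\eta_m(T_Bv)_m+(\eta_m-\eta_{m-1})B_{m-1}v_{m-1}.
\]
For large $J$ this has norm at most $3t_m$. Thus $K_0(B)\ge|v_0|/3$, and we conclude by \eqref{E:Kp}.
\end{proof}

\subsection{Shadowing}\label{SS:shadow}

Fix $r_1\in(0,r_0)$ with $8e^\chi Dr_1^\alpha\le1$. Since $c\alpha\ge1$, Lemmas \ref{L:pert} and \ref{L:glue} show that
\begin{equation}\label{E:tube}
\|B'_n-B_n\|\le D(r_1e^{-cL_n})^\alpha\ \text{ for all }n\quad\Longrightarrow\quad\tfrac12\le\frac{K_n(B')}{K_n(B)}\le2 .
\end{equation}

\begin{lemma}\label{L:close}
Let $\bV\in\Sigma_0$. Let $y,y'$ be full orbits such that $y_n$ and $y'_n$ are within $r_1e^{-cL_n}$ of $z_n$ for $|n|\le N$. Then $|y_0-y'_0|\le Ce^{-\chi N/2}$.
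\end{lemma}

\begin{proof}
For $-N\le n<N$ let $B'_n$ be the mean of $Df$ on the segment $[y_n,y'_n]$. For other $n$ let $B'_n=B_n$. By \eqref{E:tube}, $K_0(B')\le8e^{L_0}$. Let $v_n=y_n-y_n'$ for $|n|\le N$, and $v_n=0$ otherwise. Then $T_{B'}v$ vanishes except at $-N$ and $N+1$, where its norm is at most $2Dr_1e^{-cL_0+c\varepsilon N}$. Apply \eqref{E:K}.
\end{proof}

\begin{prop}\label{P:shadow}
If $\delta$ is small, there is a continuous map $\pi_0:\Sigma_0\to\hL$ with $\pi_0\circ\sigma=\hf\circ\pi_0$ such that, for $y=\pi_0\bV$ and all $n$:
\begin{itemize}
\item[(i)] $d(\hf^ny,x)\le C\delta e^{-cL_n}$ for all $x\in V_n$;
\item[(ii)] if $\hf^mx\in V_m$ for all $m$, then $y=x$;
\item[(iii)] if $\bV$ is recurrent, then $|L(\hf^ny)-L_n|\le3$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose first that $\bV$ has period $p$. By \eqref{E:K}, $T_B$ is injective on $p$-periodic sequences. So $1$ is not an eigenvalue of $B_{p-1}\cdots B_0$.

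Choose $N$ with $\|Df^N_z\|_\kappa\le\frac14$ on $\Lambda$. For small $\delta$, every product of $N$ consecutive $B_n$ is within $\frac14$ of some $Df^N_z$. By Nussbaum's formula \cite{Nu}, the essential spectral radius of $B_{p-1}\cdots B_0$ is then less than $1$. Hence $1$ is not in its spectrum, and $T_B$ is invertible on $p$-periodic sequences.

On these sequences use the norms $|v|_*=\sup_n e^{cL_n}|v_n|$ and $|\xi|_{**}=\sup_n e^{(c+1)L_n}|\xi_n|$. Since $(c+1)\varepsilon\le\chi$, Lemma \ref{L:glue} gives $|T_B^{-1}\xi|_*\le4|\xi|_{**}$. The sequence $z+v$ is an orbit if and only if $T_Bv=\xi(v)$, where
\[
\xi(v)_m=f(z_{m-1}+v_{m-1})-z_m-B_{m-1}v_{m-1}.
\]
We have $|\xi(0)|_{**}\le\delta$ by (V2). On the ball $|v|_*\le8\delta$, the map $\xi$ has Lipschitz constant at most $2D(8\delta)^\alpha\le\frac18$. The contraction principle gives a periodic orbit $y$ with
\begin{equation}\label{E:shadow}
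|y_n-z_n|\le8\delta e^{-cL_n}\quad\text{for all }n .
\end{equation}

For a general $\bV$, take periodic paths that agree with $\bV$ on longer and longer windows. By Lemma \ref{L:close} their orbits converge coordinatewise. The limit $y$ is a full orbit satisfying \eqref{E:shadow}, so it lies in $\hL$ by C3). Put $\pi_0\bV=y$. Lemma \ref{L:close} shows that $y$ is the only full orbit satisfying \eqref{E:shadow} and that $\pi_0$ is continuous. It also gives (ii).

For (i), take $n=0$. The difference $z_m-(x^0)_m$ is, up to sign, a telescoping sum of the terms $(x^j-\hf x^{j-1})_{m-j}$, with $j$ between $0$ and $m$. By (V2) the $j$-th term is at most $D^{|m|-|j|}2^{|j|}\delta e^{-cL_0}$. As $D\ge4$, the sum is at most $2D^{|m|}\delta e^{-cL_0}$. Together with \eqref{E:shadow} and (V2), this proves (i).

Let $\bV$ be recurrent. By \eqref{E:tube} and Lemma \ref{L:glue}, $\frac16K(x^n)\le K(\hf^ny)\le8e^{\ell_n}$. Hence $|\ell(\hf^ny)-\ell_n|\le3$ for all $n$. The relations \eqref{E:env} hold along every edge. Iterating them gives
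\[
L^\pm(V_n)=\max\Big\{\max_{0\le m<N}(\ell_{n\pm m}-\varepsilon m),\ L^\pm(V_{n\pm N})-\varepsilon N\Big\}.
\]
By recurrence the last entry tends to $-\infty$ along a subsequence. So $L_n=\sup_m(\ell_m-\varepsilon|m-n|)$, and (iii) follows.
\end{proof}

Let $Y=\pi_0(\Sigma_0^\#)$. A {\it code} of $y\in Y$ is a recurrent path $\bV$ with $\pi_0\bV=y$. Let $I(y)$ be the set of the vertices $V_0$ of codes of $y$, and let $Z(V)=\{y\in Y:V\in I(y)\}$. Write $V\sim W$ if $Z(V)\cap Z(W)\ne\emptyset$.

If $V\sim W$, then $|L(V)-L(W)|\le6$ by (iii), and points of $V$ and $W$ are within $C\delta e^{-cL(V)}$ of each other by (i). We now fix $\delta$ so small that Lemma \ref{L:close} gives the second of the following two properties. The first follows from (V1).
\begin{itemize}
\item[(B1)] Each cell is related by $\sim$ to finitely many cells. In particular each $I(y)$ is finite.
\item[(B2)] Let $\bV,\bW\in\Sigma_0$. Suppose that for each $|n|\le N$ the cells $V_n$ and $W_n$ are joined by a chain of at most three relations $\sim$. Then $|(\pi_0\bV)_0-(\pi_0\bW)_0|\le Ce^{-\chi N/2}$. If such chains exist for all $n$, then $\pi_0\bV=\pi_0\bW$.
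\end{itemize}

\subsection{Construction of a Markov partition}

We apply the refinement of Sinai and Bowen to the sets $Z(V)$. Suppose $I(y)\cap I(y')\ne\emptyset$, and choose codes of $y$ and $y'$ with the same vertex at time $0$. Follow the code of $y$ at times $n\ge0$ and the code of $y'$ at times $n\le0$. Let $[y,y']$ be the image of this recurrent path under $\pi_0$. By (B2), it depends neither on the codes nor on the common vertex. It belongs to $Z(V)$ for every $V\in I(y)\cap I(y')$.

For $y\in Z(V)$ let
\[
W^s(y,V)=\{[y,z]:z\in Z(V)\},\qquad W^u(y,V)=\{[z,y]:z\in Z(V)\}.
\]
Fix any code of $y$ with vertex $V$ at time $0$. Then $W^s(y,V)$ consists of the points having a code that agrees with it at all times $n\ge0$. The set $W^u(y,V)$ is described in the same way with $n\le0$.

Write $y\approx y'$ if $I(y)=I(y')$ and, for every $V\in I(y)$, every cell $W$ and $\tau=s,u$,
\[
W^\tau(y,V)\cap Z(W)\ne\emptyset\iff W^\tau(y',V)\cap Z(W)\ne\emptyset .
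\]
Let $\mathcal R$ be the set of equivalence classes. By (B1), each $Z(V)$ is a finite union of classes. Each class is a Boolean combination of analytic sets, so it is universally measurable. For $R\in\mathcal R$ let $I(R)$ be the common value of $I$ on $R$.

\begin{lemma}\label{L:markov}
Let $y\approx y'$ and $y''=[y,y']$. Then $\hf^ny''\approx\hf^ny$ and $\hf^{-n}y''\approx\hf^{-n}y'$ for all $n\ge0$.
\end{lemma}

\begin{proof}
We first show that $y''\approx y$. Let $V\in I(y)$. Then $V\in I(y'')$, $W^s(y'',V)=W^s(y,V)$ and $W^u(y'',V)=W^u(y',V)$. So we only need $I(y'')\subset I(y)$.

Let $W\in I(y'')$. Then $Z(W)$ meets $W^s(y,V)$ at a point $z$. It also meets $W^u(y',V)$, and therefore it meets $W^u(y,V)$ at a point $z'$. Computed with the vertex $V$, the bracket $[z,z']$ is $y$. Computed with $W$, it lies in $Z(W)$. Thus $W\in I(y)$.

We next show that $\hf y''\approx\hf y$. The roles of $y$ and $y''$ are symmetric, since $y''=[y,y'']$ and $y=[y'',y]$. Let $V_1\in I(\hf y)$, and let $\bV$ be a code of $y$ with this vertex at time $1$. As $V_0\in I(y'')$, the point $y''$ has a code $\bV''$ that agrees with $\bV$ at times $n\ge0$. Hence $V_1\in I(\hf y'')$ and $W^s(\hf y'',V_1)=W^s(\hf y,V_1)$.

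Suppose that $\hf z\in W^u(\hf y,V_1)\cap Z(W_1)$. Then $z$ has a code $\mathbf Z$ that agrees with $\bV$ at times $n\le1$, and a code $\bW$ with vertex $W_1$ at time $1$. So $z\in W^u(y,V_0)\cap Z(W_0)$. Since $y\approx y''$, there is $z'\in W^u(y'',V_0)\cap Z(W_0)$. Let $z''=[z,z']$. Computing this bracket with $\bW$ shows that $\hf z''\in Z(W_1)$. Computing it with $\mathbf Z$ gives a code of $z''$ that agrees with $\bV''$ at times $n\le1$. So $\hf z''\in W^u(\hf y'',V_1)\cap Z(W_1)$. By symmetry, $\hf y''\approx\hf y$.

Since $\hf y''=[\hf y,\hf y'']$, the argument can be repeated, which gives the first assertion. The second follows by reversing time.
\end{proof}

\subsection{The coding}\label{SS:coding}

Let $\Sigma$ be the Markov shift with vertex set $\mathcal R$ and an edge $R\to R'$ whenever $\hf R\cap R'\ne\emptyset$. Let $\mathcal F_t$ be the finite set of classes contained in some $Z(V)$ with $L(V)\le t+3$. By Proposition \ref{P:shadow}(iii), $L$ is bounded on each class, and a class that meets $\{L\le t\}$ belongs to $\mathcal F_t$. So the graph is locally finite.

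By Lemma \ref{L:markov} and induction, every finite path $R_m\cdots R_n$ is {\it realized} by some $y\in Y$, in the sense that $\hf^jy\in R_j$ for $m\le j\le n$. Let $\bR\in\Sigma$. Take codes of points that realize longer and longer pieces of $\bR$. The sets $I(R_j)$ are finite, so a diagonal argument gives $\bV\in\Sigma_0$ with $V_j\in I(R_j)$ for all $j$. Put
\[
\pi(\bR)=\pi_0(\bV).
\]
Any two elements of $I(R_j)$ are related by $\sim$. So (B2) shows that $\pi$ is well defined and H\"older, and clearly $\pi\circ\sigma=\hf\circ\pi$. If $\bR$ is recurrent, then so is $\bV$. Proposition \ref{P:shadow} then gives the following, for $\bR,\bR'\in\Sigma^\#$ and $y=\pi\bR$:
\begin{gather}
|L(y)-L(V)|\le9\ \text{ for all }V\in I(R_0),\qquad R_0\in\mathcal F_{L(y)},\label{E:level}\\
R_0=R'_0\ \Longrightarrow\ d(y,\pi\bR')\le Ce^{-cL(y)}.\label{E:diam}
\end{gather}

{\it Proof of} (a). Let $\bR,\bR'\in\Sigma^\#$ have the same image $y$. Suppose that $R_m=R'_m$ and $R_n=R_n'$ for some $m<n$. We claim that $R_j=R'_j$ for $m\le j\le n$.

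Let $z$ realize $R_m\cdots R_n$ and let $z'$ realize $R'_m\cdots R'_n$. Applying Lemma \ref{L:markov} at time $m$ and then at time $n$, we can replace $z'$ by a point that still realizes $R'_m\cdots R'_n$ and has $\hf^jz'\approx\hf^jz$ for $j\le m$ and for $j\ge n$. For $m\le j\le n$, both $I(R_j)$ and $I(R'_j)$ meet $I(\hf^jy)$. So at every time, the codes of $z$ and $z'$ are joined by at most three relations $\sim$. By (B2), $z=z'$, which proves the claim.

There is $t$ such that $L(\hf^jy)\le t$ for infinitely many positive and infinitely many negative $j$. At these times $R_j\in\mathcal F_t$, by \eqref{E:level}. The claim now gives
\begin{equation}\label{E:mult}
\#\big(\pi^{-1}(y)\cap\Sigma^\#\big)\le(\#\mathcal F_t)^2 .
\end{equation}

{\it Proof of} (b). By Lemma \ref{L:ae}, $\mu$-almost every $x$ has an itinerary through the cells. By Poincar\'e recurrence, each edge of this itinerary is repeated infinitely often in both directions. So the itinerary belongs to $\Sigma_0^\#$, and $x\in Y$ by Proposition \ref{P:shadow}(ii). Let $\iota:Y\to\Sigma$ send a point to its itinerary through $\mathcal R$. This map is universally measurable, commutes with the shifts, and satisfies $\pi\circ\iota=\mathrm{id}$. Take $m=\iota_*\mu$.

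{\it Proof of} (c). The measure $m$ is carried by $\Sigma^\#$, and a finite-to-one factor map preserves entropy. By \eqref{E:level}, $L<\infty$ almost everywhere for $\pi_*m$. So Lemma \ref{L:ae} applies. This completes the proof of Theorem \ref{T:code}. \qed

\section{Proof of Theorem \ref{T:bern}}\label{S:srb}

\subsection{The unstable Jacobian}

We normalize Haar measure on each finite dimensional subspace of $X$ so that its unit ball has measure one. This defines $|\det|$ for isomorphisms between such subspaces. It is multiplicative, and in dimension $k$ it satisfies $\|A^{-1}\|^{-k}\le|\det A|\le\|A\|^k$.

\begin{lemma}\label{L:jac}
Let $\Sigma'$ be an irreducible component of $\Sigma$. On a higher block presentation of $\Sigma'$ there is a function $\tilde\phi$, bounded above and satisfying \eqref{E:var}, such that $\int\tilde\phi\,dm=-\sum_i\lambda_i^+(\pi_*m)$ for every ergodic $m$ on $\Sigma'$.
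\end{lemma}

\begin{proof}
Let $\mathcal T$ be the set of recurrent $\bR\in\Sigma'$ such that $\pi\bR$ has a dichotomy \eqref{E:dich} with some rate $\chi'>0$. By Theorem \ref{T:code}(c), $\mathcal T$ has full measure for every ergodic $m$. In particular it contains the periodic paths, so it is dense.

Let $\bR\in\mathcal T$, $y=\pi\bR$, $A_n=Df_{y_n}$ and $L=L(y)$. For $w\in X$, define $G_n=A_0^nP_0^sw$ for $n\ge0$ and $G_n=-A_0^nP^u_0w$ for $n<0$. The sequence $G$ is bounded, and $T_yG$ equals $w$ at time $0$ and vanishes elsewhere. So \eqref{E:K} gives
\begin{equation}\label{E:green}
|G_n|\le e^{L+\varepsilon|n|-\chi|n|}|w|,\qquad \|(A_0^n|_{E^u_0})^{-1}\|\le e^{L-\chi n}\quad(n\ge1).
\end{equation}
For the second bound, place the vector $w$ at time $n$ instead of time $0$.

Let $\bR'\in\mathcal T$ agree with $\bR$ on $[-N,N]$, and mark its objects with primes. By \eqref{E:level}, $|L-L'|\le18$. By \eqref{E:diam} and the H\"older property of $\pi$, we have $d(y,y')\le C\min\{e^{-cL},\theta^N\}$ for some $\theta<1$. Since $c\beta=4$,
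\[
\eta:=e^{2L}d(y,y')^\beta\le C\theta^{\beta N/2}.
\]
By the choice of $\beta$, $\|A_n-A'_n\|\le Ce^{\chi|n|}d(y,y')^\beta$. Also $(T_y(G-G'))_{n+1}=(A_n-A_n')G'_n$. So \eqref{E:K} and \eqref{E:green} give $\|P_0^u-P_0'^u\|\le C\eta$, and likewise $\|P^u_1-P_1'^u\|\le C\eta$.

Let $N$ be at least a large constant $N_0$. For $j=0,1$, the map $P_j'^u:E_j^u\to E_j'^u$ is then an isomorphism that distorts norms by a factor $1+O(\eta)$. By irreducibility, $k=\dim E^u_0$ is constant on $\mathcal T$. On $E_0^u$ we have
\[
A_0'P_0'^u-P_1'^uA_0=P_1'^u(A_0'-A_0).
\]
The right side has norm at most $Ce^Ld(y,y')^\beta$. The inverse of $P_1'^uA_0|_{E_0^u}$ has norm at most $Ce^L$. So the function $\phi(\bR)=-\log|\det(A_0|_{E^u_0})|$ satisfies $|\phi(\bR)-\phi(\bR')|\le Ck\eta$.

Thus $\phi$ extends continuously to $\Sigma'$. It satisfies \eqref{E:var} in the presentation by blocks of length $2N_0+1$, to which we now pass. It is bounded below by $-k\log D$. By Birkhoff's theorem and Theorem \ref{T:met}, $\int\phi\,dm=-\sum_i\lambda_i^+(\pi_*m)$.

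It remains to make $\phi$ bounded above. Fix a vertex $R_*$, and for each vertex $R$ put
\[
u(R)=\sup\Big\{\sum_{0\le j<n}\phi(\sigma^j\bR):\ n\ge0,\ R_0=R_*,\ R_n=R\Big\}.
\]
This is finite, by \eqref{E:green} and \eqref{E:level}. By \eqref{E:var}, such a sum changes by a bounded amount if the path is altered outside $[0,n]$. Concatenating paths therefore gives $u(R_1)\ge u(R_0)+\phi(\bR)-\mathrm{const}$ for all $\bR\in\Sigma'$.

So $\tilde\phi(\bR)=\phi(\bR)+u(R_0)-u(R_1)$ is bounded above. It satisfies \eqref{E:var} after one more passage to blocks. The coboundary $\tilde\phi-\phi$ is bounded above. By Birkhoff's theorem and recurrence, its integral is zero for every ergodic measure.
\end{proof}

\subsection{Proof of Theorem \ref{T:bern}}

Exponents above $\kappa$ are isolated. So every ergodic hyperbolic measure is $\chi$-hyperbolic for some rational $\chi\in(0,\min\{1,|\kappa|\})$, and it suffices to fix $\chi$. By Theorem \ref{T:code}(b), such a measure $\mu$ is isomorphic to an ergodic measure $m$ carried by one of the countably many irreducible components $\Sigma'$ of $\Sigma$.

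If $\mu$ is an equilibrium state of a H\"older function $\phi$, then by Theorem \ref{T:code}(c), $m$ is an equilibrium state of the bounded H\"older function $\bR\mapsto\phi((\pi\bR)_0)$ on $\Sigma'$.

Suppose that $\mu$ satisfies Pesin's formula, and take $\tilde\phi$ from Lemma \ref{L:jac}. By Ruelle's inequality, $h_{m'}(\sigma)+\int\tilde\phi\,dm'\le0$ for every invariant $m'$ on $\Sigma'$. Equality holds for $m$, so $m$ is an equilibrium state of $\tilde\phi$.

In both cases, Theorem \ref{T:eq} shows that $m$ is determined by $\Sigma'$ and is Bernoulli up to a period.

Finally, suppose that $\mu$ has maximal entropy. By Theorem \ref{T:gur}, the number of loops of length $n$ at a vertex $R$ of $\Sigma'$ is at least $\mathrm{const}\cdot e^{nh}$, for large multiples $n$ of the period. These loops project to fixed points of $f^n$. By \eqref{E:level} and \eqref{E:mult}, the multiplicity of the projection is bounded independently of $n$. This proves \eqref{E:per}. \qed

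\section{Proof of Theorem \ref{T:mme}}\label{S:mme}

Put $\gamma=h/2$ and $\chi=\min\{h/8,|\kappa|/2,1/2\}$. We use the constants and the coding of Section \ref{S:code} for this $\chi$.

Let $\nu$ be an ergodic measure with $\lambda_1(\nu)>0$. By \eqref{E:area}, $\lambda_1$ is simple and all other exponents are at most $\max\{-\lambda_1,\kappa\}$. By Ruelle's inequality, $h_\nu(f)\le\lambda_1$. Call $\nu$ {\it expanding} if $\lambda_1(\nu)>\gamma$. Thus every ergodic measure with entropy greater than $\gamma$ is expanding, and every expanding measure is $\chi$-hyperbolic.

Let $\nu$ be expanding and let $x$ be $\nu$-typical. Choose a unit vector $e_0\in E^u_0$, and write $A_0^ne_0=e^{S_n}e_n$ with $|e_n|=1$, for $n\in\Z$. Call $n$ a {\it record} if $S_n-\gamma n\ge S_m-\gamma m$ for all $m\le n$. Since $\lambda_1>\gamma$, records exist, and by Birkhoff's theorem they have a positive density.

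A {\it gap} is an interval $[n^-,n^+)$ between consecutive records. In a gap,
\begin{equation}\label{E:gap}
S_j-S_{n^-}\le\gamma(j-n^-)\qquad(n^-\le j<n^+).
\end{equation}
Let $\Gamma(x)$ be the length of the gap containing $0$, and let $b_M(\nu)=\nu\{\Gamma>M\}$. We show that long gaps cost entropy, and that $L$ is often bounded when long gaps are rare.

\subsection{Curves in a Banach space}

Fix an integer $r\ge2$. A $C^r$ curve $\omega:[0,1]\to X$ is {\it $\rho$-bounded} if $|\omega^{(s)}|\le\rho$ for $1\le s\le r$. A {\it piece} is an affine map $\tau:[0,1]\to[0,1]$.

\begin{lemma}\label{L:yom}
There is $C_r$, depending only on $r$, such that for every $q\ge1$ the following holds for some $\rho>0$. Let $\omega$ be a $\rho$-bounded curve that comes within $\rho$ of $\Lambda$, and let $z\in X$. Then each of the sets
\[
\{t:|f^q\omega(t)-z|\le\rho\},\qquad\{t:|(f^q\omega)'(t)|\le\rho\}
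\]
is covered by the images of at most $C_rD^{q/r}$ pieces $\tau$ such that $f^q\omega\tau$ is $\rho$-bounded.
\end{lemma}

\begin{proof}
The derivatives of $f^q$ up to order $r$ are bounded near $\Lambda$. For small $\rho$, the chain rule gives $|(f^q\omega)^{(r)}|\le D^q\rho+O(\rho^2)\le2D^q\rho$. Divide $[0,1]$ into $\lceil(2D^q)^{1/r}\rceil$ equal intervals, and rescale one of them to $[0,1]$. We get a curve $u$ with $|u^{(r)}|\le\rho$. Its Taylor polynomial $P$ of degree $r-1$ satisfies $|(u-P)^{(s)}|\le\rho$ for $0\le s\le r$.

Let $Q=P-z$ for the first set and $Q=P'$ for the second. Then $|Q|\le2\rho$ on the set to be covered. The values of $Q$ span a space of dimension at most $r$. By John's theorem this space has a Euclidean norm with $|\cdot|\le|\cdot|_e\le\sqrt r\,|\cdot|$. The set $\{t\in[0,1]:|Q(t)|_e^2\le4r\rho^2\}$ is defined by a polynomial inequality of degree at most $2r-2$, so it is a union of at most $r$ intervals.

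Let $\tau$ parametrize one of these intervals. The polynomial $Q\tau$ is bounded by $2\sqrt r\rho$ on $[0,1]$. By Markov's inequality, applied to its compositions with linear functionals, its derivatives are $O_r(\rho)$. So the derivatives of $u\tau$ of orders $1$ to $r$ are $O_r(\rho)$. A further division into $O_r(1)$ equal parts finishes the proof.
\end{proof}

\begin{lemma}\label{L:slide}
Let $\nu$ be expanding and let $\rho>0$. There are an affine $\rho$-bounded curve $\omega$ and a set $H\subset\hL$ of positive measure with the following property. For each $x\in H$ there is $t_x\in[0,1]$ such that
\[
|f^j\omega(t_x)-x_j|\le\tfrac12\rho e^{-\chi j}\quad(j\ge0),
\]
and $e^{-S_j}|(f^j\omega)'(t_x)|$ has a finite positive limit as $j\to\infty$.
\end{lemma}

\begin{proof}
Take a set $H$ of positive measure on which \eqref{E:dich} holds with $\chi'>\chi$, $\varepsilon'=\chi/4$ and one constant $C_0$. For $x\in H$ and $j\ge0$, the norms
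\[
|w|_j=\sup_{k\ge0}e^{\chi'k}\max\{|A^k_jP_j^sw|,\ |A_j^{-k}P^u_jw|\}
\]
satisfy $\frac12|w|\le|w|_j\le C_0e^{\varepsilon'j}|w|$. In these norms $A_j$ contracts $E^s_j$ by $e^{-\chi'}$ and expands $E_j^u$ by $e^{\chi'}$.

Let $Q_j=\{z:|z-x_j|_j\le\rho_1e^{-\chi j}\}$, with $\rho_1\le\rho/4$. Given $\eta>0$, we can take $\rho_1$ so small that on $Q_j$ the operator $Df-A_j$ has norm at most $\eta e^{-\chi j/2}$ from $|\cdot|_j$ to $|\cdot|_{j+1}$.

Say that a curve in $Q_j$ {\it crosses} $Q_j$ if it is tangent to the cone $|P_j^sw|_j\le|P^u_jw|_j$ and joins the two faces $|P^u_j(z-x_j)|_j=\rho_1e^{-\chi j}$. For small $\eta$ the cones are preserved, and the image of a curve crossing $Q_j$ contains a curve crossing $Q_{j+1}$. Shrink $H$ so that $x_0$ and $\pm e_0$ are nearly constant on it. Then one segment $\omega$ of length $\rho$ contains a curve crossing $Q_0$ for every $x\in H$. Nested intervals give $t_x$ with $f^j\omega(t_x)\in Q_j$ for all $j$.

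Let $w_j=(f^j\omega)'(t_x)$. The slope $a_j=|P_j^sw_j|_j/|P_j^uw_j|_j\le1$ satisfies $a_{j+1}\le e^{-\chi'}a_j+\eta e^{-\chi j/2}$. So $a_j=O(e^{-\chi j/2})$, and $|w_j|/|P_j^uw_j|\to1$. Also $|P^u_{j+1}w_{j+1}|=e^{S_{j+1}-S_j}|P_j^uw_j|(1+O(\eta e^{-\chi j/2}))$. The product of these error factors converges to a positive number.
\end{proof}

\subsection{Long gaps cost entropy}

\begin{prop}\label{P:entropy}
For each $\eta>0$ there is $M$ such that every expanding $\nu$ satisfies
\[
h_\nu(f)\le h-(h-\gamma)\,b_M(\nu)+\eta .
\]
\end{prop}

\begin{proof}
Let $\eta'>0$. Choose $r$ with $(\log D)/r<\eta'$, then $q$ with $\log(6C_r)/q<\eta'$, and then $\rho$ from Lemma \ref{L:yom}. There is $C_\rho$ such that, for every $k$, the set $\Lambda$ has a $(k+1,\rho/2)$-spanning subset with at most $C_\rho e^{(h+\eta')k}$ points. Choose $M$ with $q/M<\eta'$ and $\log(5D^qC_\rho)/M<\eta'$. None of these choices depends on $\nu$.

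Take $\omega$ and $H$ from Lemma \ref{L:slide}. Passing to a subset of $H$ of positive outer measure, we find $j_*$ and $n_*$ such that the following hold for all $x\in H$.
\begin{itemize}
\item $|(f^j\omega)'(t_x)|\le4e^{S_j-S_i}|(f^i\omega)'(t_x)|$ for $j\ge i\ge j_*$.
\item For $n\ge n_*$, the gaps longer than $M$ that lie in $[j_*+q,n)$ have total length at least $(b_M(\nu)-\eta')n$.
\end{itemize}
The second property follows from Birkhoff's theorem, since the gap containing $n$ has length $o(n)$.

Let $n\ge n_*$ be a multiple of $q$. To each of these long gaps $[n^-,n^+)$ associate the {\it neutral interval} $[j_0,j_1]$, where $j_0=q\lfloor n^-/q\rfloor$ and $j_1=q\lfloor(n^+-1)/q\rfloor$. There are at most $n/M$ neutral intervals. Their interiors are disjoint, and their total length $n_1$ is at least $(b_M(\nu)-2\eta')n$. By \eqref{E:gap},
\begin{equation}\label{E:neutral}
|(f^j\omega)'(t_x)|\le4D^qe^{\gamma(j-j_0)}|(f^{j_0}\omega)'(t_x)|\qquad(j_0\le j\le j_1).
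\end{equation}
The rest of $[0,n]$ consists of at most $n/M+1$ {\it regular intervals}.

The {\it type} of $x$ consists of its family of neutral intervals and, for each regular interval, an orbit from the spanning set that stays within $\rho/2$ of $(x_j)$ on that interval. There are at most $3^{n/q}$ families of neutral intervals. For each of them there are at most $C_\rho^{n/M+1}e^{(h+\eta')(n-n_1)}$ types.

Fix a type. For $j=0,q,2q,\dots,n$ we construct pieces $\tau$, covering all $t_x$ of this type, such that $f^i\omega\tau$ is $\rho$-bounded for all multiples $i\le j$ of $q$. Pieces containing no such $t_x$ are discarded. We start from the identity.

In a regular interval, $f^{j+q}\omega(t_x)$ is within $\rho$ of a point given by the type. We apply Lemma \ref{L:yom} to $f^j\omega\tau$, with the first set.

At the start of a neutral interval we divide each piece into $\lceil4D^q\rceil$ equal parts. Before each step in that interval we divide each piece into $\lceil e^{\gamma q}\rceil$ equal parts. Let $\tau_0$ be the piece at time $j_0$ from which a current piece $\tau$ descends. Then $|\tau'|\le(4D^q)^{-1}e^{-\gamma(j+q-j_0)}|\tau_0'|$. Since $f^{j_0}\omega\tau_0$ is $\rho$-bounded, \eqref{E:neutral} gives $|(f^{j+q}\omega\tau)'|\le\rho$ at the parameters corresponding to the points $t_x$. We apply Lemma \ref{L:yom} with the second set.

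Summed over all types, the number of final pieces is at most
\[
\big(6C_rD^{q/r}\big)^{n/q}\,\big(5D^qC_\rho\big)^{n/M+1}\,\max e^{\gamma n_1+(h+\eta')(n-n_1)} .
\]
Its exponential growth rate is at most $h-(h-\gamma)b_M(\nu)+(4+h)\eta'$.

For a final piece $\tau$, all the curves $f^j\omega\tau$, $0\le j\le n$, have length at most $D^q\rho$. Given $\rho'>0$, divide each final piece into $\lceil D^q\rho/\rho'\rceil$ parts. Points $x\in H$ whose $t_x$ lie in the same part stay $3\rho'$-close at all times $j\le n$ beyond a constant, by Lemma \ref{L:slide}. So the same growth rate bounds the number of Bowen balls of any fixed radius needed to cover $\{x_0:x\in H\}$. By Katok's entropy formula \cite{K}, it bounds $h_\nu(f)$. Take $\eta'=\eta/(4+h)$.
\end{proof}

\subsection{Rare long gaps give uniform hyperbolicity constants}

\begin{prop}\label{P:block}
There is $b_*>0$ with the following property. For each $M\ge1$ there is $L_*$ such that $\nu\{L\le L_*\}\ge\frac12$ for every expanding $\nu$ with $b_M(\nu)\le b_*$.
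\end{prop}

\begin{proof}
Let $\eta=\varepsilon/(8\log D)$ and $b_*=\eta/8$. By the maximal ergodic theorem, the points $x$ such that
\[
\#\{|m|\le N:\Gamma(\hf^mx)>M\}\le\eta(2N+1)\quad\text{for all }N\ge0
\]
form a set of measure at least $1-4b_*/\eta=\frac12$. Let $x$ be such a point. If $\Gamma(\hf^mx)=g>M$, then all $g$ times in that gap are counted for $N=|m|+g$. So $g\le\eta(2|m|+2g+1)$. It follows that $\Gamma(\hf^mx)\le M+4\eta|m|$ for all $m$.

Put $H_m=D^Me^{\varepsilon|m|/2}$, so that $D^{\Gamma(\hf^mx)}\le H_m$. The increments of $S$ are at most $\log D$. Comparing with the first record after $m$, we get
\begin{equation}\label{E:grow}
e^{S_m-S_j}\ge e^{\gamma(m-j)}/H_m\qquad(j\le m).
\end{equation}
Apply \eqref{E:area}, with exponent $2\chi$, to the pair $(e_j,w)$. Since $\gamma\ge4\chi$,
\[
\dist(A_j^{m-j}w,\R e_m)\le CH_me^{-2\chi(m-j)}|w|\qquad(j\le m).
\]

Let $v$ be finitely supported, with $\xi=T_xv$ and $\|\xi\|_n\le1$. Write $v_m=s_me_m+w_m$ with $|w_m|=\dist(v_m,\R e_m)$. From $v_m=\sum_{j\le m}A_j^{m-j}\xi_j$ we get $|w_m|\le CH_me^{\chi|m-n|}$. Hence
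\[
|s_{m+1}-e^{S_{m+1}-S_m}s_m|=|\xi_{m+1}-w_{m+1}+A_mw_m|\le CH_me^{\chi|m-n|}.
\]
Since $s_m=0$ for large $m$, \eqref{E:grow} gives
\[
|s_n|\le C\sum_{m\ge n}H_m^2e^{-(\gamma-\chi)(m-n)}\le CD^{2M}e^{\varepsilon|n|}.
\]
So $K(\hf^nx)\le CD^{2M}e^{\varepsilon|n|}$ for all $n$. This bounds $L(x)$ in terms of $M$.
\end{proof}

\subsection{Proof of Theorem \ref{T:mme}}

Apply Proposition \ref{P:entropy} with $\eta=(h-\gamma)b_*/2$, and put $h_0=h-\eta>\gamma$. Every ergodic $\nu$ with $h_\nu(f)>h_0$ is expanding and has $b_M(\nu)\le b_*$. So $\nu\{L\le L_*\}\ge\frac12$ by Proposition \ref{P:block}. Let $\mathcal F=\mathcal F_{L_*}$, a finite set of vertices. By \eqref{E:level} and Theorem \ref{T:code}(c),
\begin{equation}\label{E:tight}
m\{R_0\in\mathcal F\}\ge\tfrac12\quad\text{for every ergodic }m\text{ on }\Sigma\text{ with }h_m(\sigma)>h_0 .
\end{equation}
So only finitely many irreducible components of $\Sigma$ have entropy greater than $h_0$. By the variational principle and Theorem \ref{T:code}, the largest of their entropies is $h$. Every ergodic measure of maximal entropy of $f$ is isomorphic to one carried by a component of entropy $h$.

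Let $\Sigma'$ be a component of entropy $h$, and let $\mathcal F'$ be the set of its vertices in $\mathcal F$. For $a,b\in\mathcal F'$, let $N_n(a,b)$ be the number of paths of length $n\ge1$ from $a$ to $b$ with no intermediate vertex in $\mathcal F'$. We claim that the matrix $\Phi(z)=\big(\sum_nN_n(a,b)z^n\big)_{a,b}$ is holomorphic for $|z|<e^{-h_0}$.

Otherwise $N_n(a,b)\ge e^{h_1n}$ for some $a,b$, some $h_1>h_0$ and infinitely many $n$. Close these paths up by a fixed path of length $k$ from $b$ to $a$. Concatenate the resulting loops independently and uniformly, and average over shifts. This gives an ergodic measure of entropy at least $h_1n/(n+k)$, for which $\mathcal F'$ has mass at most $(k+1)/(n+k)$. For large $n$ this contradicts \eqref{E:tight}, and the claim follows.

Fix $a\in\mathcal F'$. The generating function of all loops at $a$ is $U(z)=[(I-\Phi(z))^{-1}]_{aa}$, so it is meromorphic for $|z|<e^{-h_0}$. Its radius of convergence is $e^{-h}$. By Pringsheim's theorem, $e^{-h}$ is a singularity of $U$, and hence a pole.

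The generating function of the first return loops at $a$ is $\Psi=1-1/U$. It has nonnegative coefficients, converges for $|z|<e^{-h}$, and extends holomorphically to $e^{-h}$ with value $1$. By Pringsheim's theorem again, its radius of convergence exceeds $e^{-h}$.

By Theorem \ref{T:gur}, $\Sigma'$ has exactly one measure of maximal entropy $m$. It is a Markov chain whose return time to $a$ has an exponential tail. So the ergodic measures of maximal entropy of $f$ are exactly the finitely many measures $\mu=\pi_*m$ obtained in this way. They are hyperbolic, and Theorem \ref{T:bern} gives the Bernoulli property and \eqref{E:per}.

Let $p$ be the period of $\Sigma'$, let $m_0$ be $m$ conditioned on one cyclic class, and let $\mu_0=\pi_*m_0$. As $\pi$ is H\"older, the lifts of H\"older functions $\phi$ and $\psi$ are within exponentially small errors of functions of the coordinates in $[-pn/4,pn/4]$. After $\psi$ is composed with $\sigma^{pn}$, the two windows are about $pn/2$ apart. The last assertion of Theorem \ref{T:gur} then gives the exponential decay of correlations. \qed

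\appendix

\section{Lyapunov Exponents, Ruelle Inequality and Entropy Formula}

For $x\in\hL$ write $A_m=Df_{x_m}$ and $A_m^k=A_{m+k-1}\cdots A_m$. The multiplicative ergodic theorem for noninjective operators over an invertible base is proved in \cite{FLQ,GTQ}. See \cite{BD} for the tempered estimates and \cite{BY} for the growth of volumes. We use it in the following form.

\begin{theorem}\label{T:met}
Assume C1) and C2), and let $\mu$ be ergodic. The exponents of $\mu$ above $\kappa$ are isolated and have finite multiplicity. On their Oseledets spaces the cocycle is invertible, with the same growth rate in both time directions.

Suppose that $0<\chi<|\kappa|$ and that $\mu$ is $\chi$-hyperbolic. Then there is $\chi'>\chi$ such that almost every $x$ has splittings $X=E^u_m\oplus E^s_m$, measurable in $x$, with the following properties. The space $E_m^u$ is finite dimensional, $A_m:E_m^u\to E_{m+1}^u$ is an isomorphism, and $A_mE^s_m\subset E^s_{m+1}$. For each $\varepsilon'>0$ there is $C(x)$ such that the projections satisfy
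\begin{equation}\label{E:dich}
\|A_m^kP^s_m\|,\ \|A_m^{-k}P^u_m\|\le C(x)e^{\varepsilon'|m|-\chi'k}\qquad(m\in\Z,\ k\ge0),
\end{equation}
where $A_m^{-k}$ is the inverse along $E^u$. Moreover $\frac1n\log|\det(A_0^n|_{E_0^u})|\to\sum_i\lambda_i^+(\mu)$.
\end{theorem}

\begin{theorem}[\cite{T}]
Under C1) and C2), the topological entropy of $f|_\Lambda$ is finite, and $h_\mu(f)\le\sum_i\lambda_i^+(\mu)$ for every ergodic $\mu$.
\end{theorem}

\begin{theorem}[\cite{BY}; see \cite{LSh} for Hilbert spaces]\label{T:pesin}
Assume C2), that $f$ is $C^2$, and that $f$ and all $Df_z$ are injective. Then every ergodic hyperbolic SRB measure on $\Lambda$ satisfies Pesin's formula.
\end{theorem}

\section{Countable Markov Shifts}

Let $\Sigma'$ be an irreducible Markov shift. Suppose that the supremum $h'$ of the entropies of its invariant measures is finite.

\begin{theorem}[\cite{BS,Sa2,Da}]\label{T:eq}
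Let $\phi:\Sigma'\to\R$ be bounded above. Suppose that for some $C>0$ and $\theta<1$, and all $N\ge0$,
\begin{equation}\label{E:var}
|\phi(\bR)-\phi(\bR')|\le C\theta^N\quad\text{if }R_n=R'_n\text{ for }|n|\le N .
\end{equation}
Then at most one invariant probability measure maximizes $h_m(\sigma)+\int\phi\,dm$. If it exists, it is isomorphic to the product of a Bernoulli scheme and a finite rotation.
\end{theorem}

The next statement collects results of Vere-Jones and Gurevich, for which see \cite{GS}. Its last assertion is the geometric ergodicity theorem of \cite{NT}.

\begin{theorem}\label{T:gur}
Let $p$ be the period of $\Sigma'$. Let $U_n$ be the number of loops of length $n$ at a vertex $a$, let $\Psi_n$ be the number of first return loops, and let $\Psi(z)=\sum_n\Psi_nz^n$. Then $h'=\limsup\frac1n\log U_n$.

A measure of maximal entropy exists if and only if $\Psi(e^{-h'})=1$ and $\Psi'(e^{-h'})<\infty$. In that case it is unique, and $e^{-nh'}U_n$ has a positive limit along $p\mathbb N$. The measure is a Markov chain whose return time to $a$ equals $n$ with probability $\Psi_ne^{-nh'}$.

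Suppose that this return time has an exponential tail, and let $m_0$ be the chain conditioned on one cyclic class. Then there are $C>0$ and $\theta<1$ such that $|\mathrm{Cov}_{m_0}(u,v)|\le C\theta^n\|u\|_\infty\|v\|_\infty$ whenever $u$ depends only on coordinates $\le j$ and $v$ only on coordinates $\ge j+n$.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{ALP} E. Araujo, Y. Lima and M. Poletti, Symbolic dynamics for nonuniformly hyperbolic maps with singularities in high dimension, {\em Mem. Amer. Math. Soc.} {\bf 301} (2024).

\bibitem{BD} L. Backes and D. Dragi\v cevi\'c, Periodic approximation of exceptional Lyapunov exponents for semi-invertible operator cocycles, {\em Ann. Acad. Sci. Fenn. Math.} {\bf 44} (2019), 183--209.

\bibitem{BO} S. Ben Ovadia, Symbolic dynamics for non-uniformly hyperbolic diffeomorphisms of compact smooth manifolds, {\em J. Mod. Dyn.} {\bf 13} (2018), 43--113.

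\bibitem{BOB} S. Ben Ovadia and D. Burguet, Generalized $u$-Gibbs measures for $C^\infty$ diffeomorphisms, arXiv:2506.18238.

\bibitem{BY} A. Blumenthal and L.-S. Young, Entropy, volume growth and SRB measures for Banach space mappings, {\em Invent. Math.} {\bf 207} (2017), 833--893.

\bibitem{Bo} R. Bowen, {\em Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms}, Lecture Notes in Math. {\bf 470}, Springer, 1975.

\bibitem{Bo2} R. Bowen, {\em On Axiom A Diffeomorphisms}, CBMS Regional Conference Series {\bf 35}, Amer. Math. Soc., 1978.

\bibitem{Bu} D. Burguet, Maximal measure and entropic continuity of Lyapunov exponents for $C^r$ surface diffeomorphisms with large entropy, arXiv:2202.07266.

\bibitem{BCS1} J. Buzzi, S. Crovisier and O. Sarig, Measures of maximal entropy for surface diffeomorphisms, {\em Ann. of Math.} {\bf 195} (2022), 421--508.

\bibitem{BCS2} J. Buzzi, S. Crovisier and O. Sarig, Continuity properties of Lyapunov exponents for surface diffeomorphisms, {\em Invent. Math.} {\bf 230} (2022), 767--849.

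\bibitem{BCS3} J. Buzzi, S. Crovisier and O. Sarig, Strong positive recurrence and exponential mixing for diffeomorphisms, preprint, 2025.

\bibitem{BS} J. Buzzi and O. Sarig, Uniqueness of equilibrium measures for countable Markov shifts and multidimensional piecewise expanding maps, {\em Ergodic Theory Dynam. Systems} {\bf 23} (2003), 1383--1400.

\bibitem{Da} Y. Daon, Bernoullicity of equilibrium measures on countable Markov shifts, {\em Discrete Contin. Dyn. Syst.} {\bf 33} (2013), 4003--4015.

\bibitem{ER} J.-P. Eckmann and D. Ruelle, Ergodic theory of chaos and strange attractors, {\em Rev. Mod. Phys.} {\bf 57} (1985), 617--656.

\bibitem{FLQ} G. Froyland, S. Lloyd and A. Quas, A semi-invertible Oseledets theorem with applications to transfer operator cocycles, {\em Discrete Contin. Dyn. Syst.} {\bf 33} (2013), 3835--3860.

\bibitem{GTQ} C. Gonz\'alez-Tokman and A. Quas, A semi-invertible operator Oseledets theorem, {\em Ergodic Theory Dynam. Systems} {\bf 34} (2014), 1230--1272.

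\bibitem{GS} B. M. Gurevich and S. V. Savchenko, Thermodynamic formalism for countable symbolic Markov chains, {\em Russian Math. Surveys} {\bf 53} (1998), 245--344.

\bibitem{K} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, {\em Publ. Math. IH\'ES} {\bf 51} (1980), 137--173.

\bibitem{Le} F. Ledrappier, Propri\'et\'es ergodiques des mesures de Sina\"\i, {\em Publ. Math. IH\'ES} {\bf 59} (1984), 163--188.

\bibitem{LSh} Z. Li and L. Shu, The metric entropy of random dynamical systems in a Hilbert space: characterization of invariant measures satisfying Pesin's entropy formula, {\em Discrete Contin. Dyn. Syst.} {\bf 33} (2013), 4123--4155.

\bibitem{LLL} Z. Lian, P. Liu and K. Lu, SRB measures for a class of partially hyperbolic attractors in Hilbert spaces, arXiv:1508.03301.

\bibitem{LLL2} Z. Lian, P. Liu and K. Lu, Existence of SRB measures for a class of partially hyperbolic attractors in Banach spaces, arXiv:1603.01582.

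\bibitem{LY} Z. Lian and L.-S. Young, Lyapunov exponents, periodic orbits and horseshoes for mappings of Hilbert spaces, {\em Ann. Henri Poincar\'e} {\bf 12} (2011), 1081--1108.

\bibitem{LWY} K. Lu, Q. Wang and L.-S. Young, Strange attractors for periodically forced parabolic equations, {\em Mem. Amer. Math. Soc.} {\bf 224} (2013), no. 1054.

\bibitem{M} R. Ma\~n\'e, Lyapounov exponents and stable manifolds for compact transformations, Lecture Notes in Math. {\bf 1007}, Springer, 1983, 522--577.

\bibitem{Ma} J. Mather, Characterization of Anosov diffeomorphisms, {\em Indag. Math.} {\bf 30} (1968), 479--483.

\bibitem{NT} E. Nummelin and P. Tuominen, Geometric ergodicity of Harris recurrent Markov chains with applications to renewal theory, {\em Stochastic Process. Appl.} {\bf 12} (1982), 187--202.

\bibitem{Nu} R. Nussbaum, The radius of the essential spectrum, {\em Duke Math. J.} {\bf 37} (1970), 473--478.

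\bibitem{R} D. Ruelle, Characteristic exponents and invariant manifolds in Hilbert space, {\em Ann. of Math.} {\bf 115} (1982), 243--290.

\bibitem{Sa2} O. Sarig, Bernoulli equilibrium states for surface diffeomorphisms, {\em J. Mod. Dyn.} {\bf 5} (2011), 593--608.

\bibitem{Sa1} O. Sarig, Symbolic dynamics for surface diffeomorphisms with positive entropy, {\em J. Amer. Math. Soc.} {\bf 26} (2013), 341--426.

\bibitem{Si} Ya. G. Sinai, Gibbs measures in ergodic theory, {\em Russian Math. Surveys} {\bf 27} (1972), 21--69.

\bibitem{Te} R. Temam, {\em Infinite-Dimensional Dynamical Systems in Mechanics and Physics}, 2nd ed., Springer, 1997.

\bibitem{T} P. Thieullen, Fibr\'es dynamiques asymptotiquement compacts. Exposants de Lyapounov. Entropie. Dimension, {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 4} (1987), 49--97.

\bibitem{Yo} Y. Yomdin, Volume growth and entropy, {\em Israel J. Math.} {\bf 57} (1987), 285--300.

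\bibitem{Y} L.-S. Young, Chaotic phenomena in three settings: large, noisy and out of equilibrium, {\em Nonlinearity} {\bf 21} (2008), T245--T252.

\end{thebibliography}

\end{document}
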